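\documentclass{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sb}{\overline{\Sigma}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\vol}{\mathrm{vol}}
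\DeclareMathOperator*{\Res}{Res}

\title{Residues and regulators of $p$-adic Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be a cohomological cuspidal automorphic representation of $\GL_n$ over a totally imaginary field with a $p$-ordinary CM type, and suppose that $\pi$ is ordinary at $p$. We construct a $p$-adic $L$-function for $\pi\times\pi^\vee$ and prove a class number formula for it. Its residue at $s=1$ is the complex residue multiplied by the regulator of the units and by a regulator attached to $\pi$. It follows that there is a pole exactly when the unit regulator is non-zero and the eigenvariety is \'etale at $\pi$ over half of the weights. In particular, a pole implies Hida's non-abelian Leopoldt conjecture at $\pi$. We assume no self-duality and use no Galois representations. For a Bianchi modular form, we show that two adjoint $p$-adic $L$-values determine the tangent line to the eigenvariety, unless both vanish.
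\end{abstract}

\section*{Introduction}

The analytic class number formula expresses the residue of a Dedekind zeta function in terms of the regulator of the units. For totally real fields, Colmez proved a $p$-adic analogue in \cite{Col88}. It shows that the $p$-adic zeta function has a pole if and only if Leopoldt's conjecture holds, that is, if and only if $p$-adic families of Hecke characters are no larger than expected.

The corresponding prediction for $\GL_n$ is Hida's non-abelian Leopoldt conjecture (see \cite{Hid98}). A cohomological cuspidal representation appears in $l+1$ consecutive degrees of cohomology, and the families through it should have codimension $l$ in weight space. When $l>0$, these families are poorly understood. The first case is that of Bianchi modular forms. Here the eigenvariety is a curve over a two-dimensional weight space, classical cusp forms lie over the diagonal, and Calegari and Mazur showed in \cite{CM09} that the curve can leave the diagonal. Barrera Salazar and Williams point to this in \cite{BW19} as an obstacle to studying exceptional zeros by the method of Greenberg and Stevens, and prove their exceptional zero formula without using families. Later work that does compute $\cL$-invariants from families, such as \cite{GR22}, depends on knowing the tangent space of the eigenvariety.

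In this paper, we show that this tangent space is governed by a $p$-adic $L$-function, just as for $\GL_1$. We prove an analogue of Colmez's formula for $\GL_n$, in every rank and every cohomological weight, over CM fields and all of their finite extensions. The main result is Theorem \ref{B} below.

\subsection*{Method and plan of the paper}

Section 1 fixes notation. Let $F$ be a totally imaginary field of degree $2r$, let $\Sigma$ be a $p$-ordinary CM type lifted from a CM subfield, and let $S$ be the corresponding set of primes above $p$. For example, $F$ may be any field containing an imaginary quadratic field in which $p$ splits. We identify $\C$ with $\C_p$. Let $\pi$ be a cuspidal representation of $\GL_n(\A_F)$ that is cohomological with coefficients $V$ and ordinary at $S$. It appears in degrees $b,\dots,b+l$, where $l=r(n-1)$. Deforming the weights in $\Sigma$ to first order gives $l$ operators of degree one on its cohomology. Their product and the Hodge star are both maps from the bottom degree to the top degree, and we define the \emph{regulator} $\Reg_\Sigma(\pi)$ to be their ratio.

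In Section 2, we attach an Eisenstein class to a CM abelian variety and restrict it to the formal group, following Kings and Sprang. In Section 3, we pair it with the classes of $\pi$ and $\pi^\vee$. Let $\cG$ be the Galois group of the maximal abelian extension of $F$ unramified outside $S$. A superscript $\Sigma$ on an $L$-function removes the factors at $S$ and at infinity.

\begin{thmA}\label{A}
There is a unique quotient $L_p(\pi\times\pi^\vee)$ of bounded measures on $\cG$ such that
\[
L_p(\pi\times\pi^\vee)(\widehat\omega)=\cE(1,\omega)\,L^\Sigma(1,\pi\times\pi^\vee\times\omega)
\]
for every Hecke character $\omega$ that is unramified outside $S$ and has $\omega_\infty=\prod_{\sigma\in\Sigma}\sigma^{-1}$. Here $\widehat\omega$ is the $p$-adic avatar of $\omega$, and $\cE$ is the product of $\gamma$-factors in \eqref{euler}.
\end{thmA}

The trivial character lies outside the range of interpolation. There is a canonical one-parameter family of characters $\langle\cdot\rangle^{s-1}$ through it, and we write $L_p(\pi\times\pi^\vee,s)$ for the restriction to this family. The Eisenstein class has a singularity at the origin of the formal group. In Section 4, we compute the resulting pole using the de Rham complex of a $p$-adic lattice. Let $R_p$ and $R_\infty$ be the $p$-adic and complex regulators of the units of $F$, formed with the embeddings in $\Sigma$.

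\begin{thmA}\label{B}
The function $L_p(\pi\times\pi^\vee,s)$ has at most a simple pole at $s=1$, and
\[
\Res_{s=1}L_p(\pi\times\pi^\vee,s)=C\cdot\frac{R_p}{R_\infty}\cdot\Reg_\Sigma(\pi)\cdot\cE(1,1)\cdot\Res_{s=1}L^\Sigma(s,\pi\times\pi^\vee).
\]
The last two factors are non-zero, and $C$ is a non-zero constant that is the same for all $\pi$ with coefficients $V$.
\end{thmA}

We have not divided by an automorphic period, since it would appear on both sides. In Section 5, we deduce the following. Throughout, eigenvarieties have fixed central character.

\begin{thmA}\label{C}
Suppose that $\pi$ is ordinary at every prime above $p$. Then $L_p(\pi\times\pi^\vee,s)$ has a pole at $s=1$ if and only if $R_p\neq0$ and the eigenvariety is \'etale at $\pi$ over the weights in $\Sb$. In this case it is smooth at $\pi$ of the dimension conjectured by Hida.
\end{thmA}

For a Bianchi modular form $f$, Corollary \ref{bianchi} expresses the tangent line to the eigenvariety through the adjoint $p$-adic $L$-values of $f$ and of its Galois conjugate. We do not prove that $\Reg_\Sigma(\pi)$ is always non-zero. Section 6 comments on this and on other open questions.

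\subsection*{Comparison to the literature}

For $n=1$ and $F$ imaginary quadratic, Theorem \ref{B} is classical (see \cite[II.5]{dS87}). For $\GL_2$ over $\Q$, where $l=0$ and there is no regulator, Hida computed the residue of the $p$-adic Rankin product in \cite{Hid88}; he discusses poles for $\GL_n$ in \cite{Hid96}. For poles of $p$-adic Asai $L$-functions of Hilbert modular forms, see \cite{LZ23}. The complex value $L(1,\Ad\,\pi)$ is related to cup products in \cite{BR17}, and Lee and Wu use such a pairing in \cite{LW} to study parallel weight Bianchi families.

The operators defining our regulator, and their relation to eigenvarieties, are due to Hansen and Thorne \cite{HT17} and to Khare and Ronchetti \cite{KR23}. Their archimedean counterparts are due to Prasanna and Venkatesh \cite{PV21}. The Eisenstein class and its restriction to the formal group come from \cite{KS25}, which builds on \cite{Kat78}. We normalise the class by trace operators, as in \cite{SV24}, and represent it by a Gaussian form, as in \cite{BCG23}. For the use of open orbits to construct measures, see \cite{Loe21}. The archimedean non-vanishing that we need is the subject of \cite{DX17} and \cite{JLLS}; we include a short proof in our case. The main new step is Section 4, which finds the operators of \cite{HT17} and \cite{KR23} in the pole of the Eisenstein class.

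\section{Preliminaries}

\subsection{Basic notation}

Fix a prime $p$ and an isomorphism $\C\cong\C_p$. Let $F$ be totally imaginary of degree $2r$, and let $\Sigma$ be the set of embeddings of $F$ lying over a CM type of a CM subfield. Let $S$ and $\overline S$ be the sets of primes above $p$ induced by $\Sigma$ and $\Sb$. We assume that $\Sigma$ is \emph{$p$-ordinary}, meaning that $S\cap\overline S=\emptyset$. Put $F_\Sigma=\prod_{v\in S}F_v$, with ring of integers $\cO_\Sigma\cong\Z_p^r$. A superscript $\Sigma$ refers to the finite places outside $S$. We view $N=\prod_{\sigma\in\Sigma}\sigma$ as a function on $F_\infty$, and also on $F_\Sigma$, where it is the norm to $\Q_p$.

If $\varepsilon\in\cO_F^\times$, then all conjugates of $N(\varepsilon)$ have absolute value one, so it is a root of unity. Choose fundamental units $\varepsilon_1,\dots,\varepsilon_{r-1}$, omit one $\sigma\in\Sigma$, and put
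\[
R_p=\det(\log_p\sigma(\varepsilon_j)),\qquad R_\infty=\det(\log|\sigma(\varepsilon_j)|)\neq0.
\]
We regard $\cG$ as a quotient of the idele class group. The image of $\cO_\Sigma^\times$ has finite index, and $\log_p\circ N$ extends uniquely to a homomorphism $\log_\Sigma:\cG\to\Q_p$. For small $s$, put $\langle x\rangle^s=\exp(s\log_\Sigma x)$.

A Hecke character $\omega$ has \emph{type $\Sigma$} if it is unramified outside $S$ and $\omega_\infty=N^{-1}$. Its avatar $\widehat\omega(x)=\omega(x)N(x_\infty)N(x_\Sigma)^{-1}$ is a character of $\cG$. These avatars are the characters that agree with $\exp(-\log_\Sigma)$ near the identity. They form a torsor under the characters of finite order, so a measure on $\cG$ is determined by its values on them.

Fix a character $\psi$ of $\A_F/F$ with conductor $\cO_v$ at each $v\in S$. The Fourier transform $\widehat\Phi(y)=\int\Phi(x)\psi(-yx)\,dx$, for the self-dual measure, takes functions of column vectors to functions of row vectors. We write $x\doteq x'$ if $x$ and $x'$ differ by a non-zero constant that depends on $\pi$ only through $V$.

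\subsection{Cuspidal cohomology}

Let $G=\GL_n$, with upper and lower Borel subgroups $B$ and $\overline B$ and diagonal torus $T$. Put $K=G(\cO_\Sigma)$, $T_0=T(\cO_\Sigma)$ and
\[
d=nr,\qquad b=rn(n-1)/2,\qquad l=r(n-1).
\]
Let $\cH=G(F_\infty)/\mathrm U(n)^r$. For a sufficiently small tame level $K^\Sigma$, write
\[
G(F)\backslash\big(\cH\times G(\A_F^f)\big)/KK^\Sigma=\bigsqcup_i\Gamma_i\backslash\cH,
\]
using representatives $g_i\in G(\A_F^f)$ that are trivial at $p$. Thus $\Gamma_i\subset K$. Let $Y=\bigsqcup Y_i$ and $X$ be the quotients of this space by $\R_{>0}$ and by $F_\infty^\times$. They are oriented manifolds of dimensions $2b+d-1$ and $2b+l$.

Let $V=V_\Sigma\otimes V_{\Sb}$ be an irreducible algebraic representation of $\mathrm{Res}_{F/\Q}G$, and let $\pi$ be a cuspidal automorphic representation such that
\[
\h^j_\infty=\h^j\big(\mathfrak{gl}_n(F_\infty),\mathrm U(n)^rF_\infty^\times;\pi_\infty\otimes V\big)
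\]
is non-zero for some $j$. By \cite[Lemmes 3.14 and 4.9]{Clo90}, $\pi_\infty$ is a twist of a unitary principal series that is determined by $V$, and $\dim\h^j_\infty=\binom{l}{j-b}$. The differentials of the relative Lie algebra complex vanish, so the Hodge star of a fixed invariant metric is an isomorphism of lines $*:\h^b_\infty\to\h^{b+l}_\infty$.

\subsection{Ordinary classes}

Let $\lambda$ be the highest weight of $V_\Sigma$, viewed as a $p$-adic character of $T(F_\Sigma)$.

\begin{dfn}
We say that $\pi$ is \emph{ordinary at $S$} if $\pi_\Sigma$ is a quotient of the unnormalised smooth induction $I=\mathrm{Ind}_B^G\theta$, for a character $\theta$ such that $\theta\lambda^{-1}$ takes values in the $p$-adic units.
\end{dfn}

This is the usual near-ordinarity, and we assume it from now on. Then $\pi_\Sigma^\vee$ is a quotient of $I'=\mathrm{Ind}_{\overline B}^G\theta^{-1}$. The normalised inducing characters of $I$ are $\mu_{v,i}=\theta_{v,i}|\cdot|^{i-(n+1)/2}$. Define
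\begin{equation}\label{euler}
\cE(s,\omega)=\prod_{v\in S}\prod_{i<j}\gamma(s,\mu_{v,j}\mu_{v,i}^{-1}\omega_v,\psi_v)^{-1}.
\end{equation}
For $i<j$, the value of $\mu_{v,j}\mu_{v,i}^{-1}$ at a uniformiser has negative valuation. This character is therefore neither $1$ nor $|\cdot|^{-1}$, so $\cE(1,1)$ is finite and non-zero.

Let $L\subset\C_p$ be a sufficiently large complete discretely valued field, with ring of integers $W$. We extend scalars from $L$ to $\C_p$ without comment. For a finite-dimensional continuous representation $P$ of $T_0$, define the spaces of measures
\[
\cD(P)=W[[K]]\otimes_{W[[B(\cO_\Sigma)]]}P,\qquad \cT(P)=W[[K]]\otimes_{W[[T_0]]}P,
\]
and define $\overline\cD(P)$ using $\overline B$. These are exact functors of $P$. Put $\delta=\lambda\theta^{-1}|_{T_0}$. Then $\cD(\delta)$ is dual to a continuous induction that contains $I\otimes V_\Sigma^\vee$.

We recall the output of Hida theory. A subscript $\pi$ denotes the generalised eigenspace, in the ordinary part, for the good Hecke eigenvalues of $\pi$ and for the eigenvalues $\theta\lambda^{-1}(t)$ of the normalised operators $U_t$ at $S$.

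\begin{prop}\label{hida}
There are Hecke-equivariant isomorphisms
\[
\h^j_\infty\otimes(\pi^\Sigma)^{K^\Sigma}\cong\h^j_c\big(X,\cD(\delta)\otimes V_{\Sb}\big)_\pi.
\]
Evaluating the image of $x\otimes w$ on $u\in I$ gives the cuspidal class with coefficients $V$ attached to $x$, $w$ and the image of $u$ in $\pi_\Sigma$. The same holds for $\pi^\vee$, $I'$ and $\overline\cD(\delta^{-1})$.
\end{prop}

\begin{proof}
For large $m$, let $J_m\subset K$ be the group of matrices that are upper triangular modulo $p^m$. Let $u_m\in I$ be the $(J_m,\theta)$-eigenvector supported on $BJ_m$ with $u_m(1)=1$. These vectors are compatible under traces and are $U_t$-eigenvectors with the stated eigenvalues. Together they generate $I$ over $K$, and each generates $I$ over $G(F_\Sigma)$.

By Hida's control theorem (see \cite{Hid95} or \cite[\S6]{KT17}), evaluation on $u_m$ identifies the ordinary part of the cohomology with the ordinary part of classical cohomology at level $(J_m,\theta)$. By \cite{Fra98} and \cite{JS81}, only $\pi$ contributes to the given eigenspace. The $\mu_{v,i}$ are distinct, so the Jacquet module of $\pi_\Sigma$ is multiplicity free, and the eigenspace in $\pi_\Sigma$ is the line spanned by the image of $u_m$. This gives the isomorphism. Compatibility under traces gives the second assertion for every $u_m$, and hence for every $u$.
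\end{proof}

\subsection{The regulator}

A continuous homomorphism $\ell:T_0\to L$ defines an extension $P_\ell$ of the trivial representation by itself. If $\ell$ is trivial on the centre, let $D_\ell$ be the connecting map on the cohomology of $X$ attached to
\[
0\to\cD(\delta)\to\cD(\delta\otimes P_\ell)\to\cD(\delta)\to0.
\]
This \emph{derived diamond operator} commutes with the Hecke operators and with change of tame level. The Hecke algebra of $K^\Sigma$ acts irreducibly on $(\pi^\Sigma)^{K^\Sigma}$, so $D_\ell$ comes from an endomorphism of $\h^*_\infty$ of degree one. Let $D_1,\dots,D_l$ be the operators attached to $t\mapsto\log_p\sigma(t_i/t_{i+1})$, for $\sigma\in\Sigma$ and $i<n$, in a fixed order.

\begin{dfn}
Let $\Reg_\Sigma(\pi)\in\C_p$ be the scalar such that $D_1\cdots D_l=\Reg_\Sigma(\pi)\cdot *$ on $\h^b_\infty$.
\end{dfn}

The orbit of $(B,\overline B)$ in the product of the two flag varieties over $\cO_\Sigma$ is open and closed, and is isomorphic to $K/T_0$. Restricting measures to it gives maps $\cD(P)\otimes\overline\cD(P')\to\cT(P\otimes P')$, natural in $P$ and $P'$. Let $\alpha$ and $\beta$ be classes attached to $\pi$ and $\pi^\vee$ by Proposition \ref{hida}. After contracting $V_{\Sb}$ with its dual, we obtain a class $\alpha\cup\beta$ with coefficients in $\cT(1)$, the space of measures on $K/T_0$. If $D_\ell$ also denotes the connecting map of $\cT(P_\ell)$, then naturality gives
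\begin{equation}\label{natural}
D_\ell(\alpha\cup\beta)=(D_\ell\alpha)\cup\beta.
\end{equation}

\section{The Eisenstein class}

\subsection{Algebraic construction}

Let $\Phi$ be a Schwartz function on column vectors $(\A_F^\Sigma)^n$ with $\int\Phi=0$. By linearity we may take it to be rational-valued. Let $\Gamma\subset G(F)\cap K$ be a torsion-free arithmetic group fixing $\Phi$. Choose a $\Gamma$-stable $\cO_F$-lattice $\Lambda\subset F^n$ under which $\Phi$ is periodic and such that $\Lambda\otimes_{\cO_F}\cO_\Sigma=\cO_\Sigma^n$.

The type $\Sigma$ identifies $F_\infty^n$ with $\C^d$. The quotient $A=\C^d/\Lambda$ is isogenous to a power of a CM abelian variety, so we may define it over $L$, with good reduction. The function $\Phi$ is a $\Gamma$-invariant zero-cycle of degree zero on $A$. It is supported on $Z=A[\mathfrak m]$ for some ideal $\mathfrak m$ prime to $S$, and has a cycle class $[\Phi]\in\h^d_Z(A,\Omega^d)$. Local cohomology vanishes below degree $d$, so equivariant cohomology gives an exact sequence
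\[
0\to\h^{d-1}_\Gamma(A,\Omega^d)\to\h^{d-1}_\Gamma(A\setminus Z,\Omega^d)\xrightarrow{\ \mathrm{res}\ }\h^d_Z(A,\Omega^d)^\Gamma\to\h^d_\Gamma(A,\Omega^d).
\]
For an integer $c>1$ with $c\equiv1\pmod{\mathfrak m}$, the trace $[c]_*$ acts on this sequence.

\begin{lem}\label{xi}
There is a unique class $\xi(\Phi)\in\h^{d-1}_\Gamma(A\setminus Z,\Omega^d)$ with residue $[\Phi]$ that is fixed by $[c]_*$. It is independent of $c$, and is compatible with enlarging $Z$ and with pull-back by equivariant isogenies whose kernel is prime to $S$.
\end{lem}

\begin{proof}
The operator $[c]_*$ acts on $\h^j(A,\Omega^d)$ by $c^{d-j}$. Hence $[c]_*-1$ is invertible on the first term, and the fixed vectors in the last term inject into $\h^d(A,\Omega^d)=L$. The class $[\Phi]$ is fixed and has degree zero, so it maps to zero and has exactly one fixed lift. The operators $[c]_*$ commute with each other, and with pull-back by an isogeny whose kernel is killed by $\mathfrak m$. The remaining assertions therefore follow from uniqueness.
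\end{proof}

In particular, if $a$ is an integer prime to $p$ and $([a]\Phi)(x)=\Phi(ax)$, then
\begin{equation}\label{pullback}
\xi([a]\Phi)=[a]^*\xi(\Phi).
\end{equation}

\subsection{Comparison with Eisenstein series}

Identify $g\in\cH$ with the Hermitian form $h(z)=|g^{-1}z|^2$ on $\C^d$. Let $w_1,\dots,w_d$ be the coordinates of the linear form $h(\cdot,z)$, so that $h(z)=\sum w_jz_j$. On $\cH\times\C^d$, put
\[
\varphi(h,z)=e^{-h(z)}\,dw_1\wedge\dots\wedge dw_d,\qquad dz=dz_1\wedge\dots\wedge dz_d.
\]
The form $dz\wedge\varphi$ is $G(F_\infty)$-invariant. It is closed, being the pull-back of a holomorphic form of top degree in $(z,w)$. Integrating along the rays $\R_{>0}h$, define
\[
E_\Phi=\int_{\R_{>0}}\ \sum_{x\in F^n\cap\cO_\Sigma^n}\Phi(x)\,\varphi(th,z-x).
\]
The sum decays rapidly as $t\to\infty$ if $z\notin Z$. It decays rapidly as $t\to0$ by Poisson summation, because $\int\Phi=0$. So $dz\wedge E_\Phi$ is a closed $\Gamma$-invariant form on $(\cH/\R_{>0})\times(A\setminus Z)$.

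\begin{prop}\label{analytic}
The form $dz\wedge E_\Phi$ represents the analytification of $\xi(\Phi)$, up to a non-zero constant depending only on $d$.
\end{prop}

\begin{proof}
The group $\Gamma$ acts freely and properly on the contractible space $\cH/\R_{>0}$. Hence the invariant forms divisible by $dz$ compute the analytic equivariant cohomology of $\Omega^d$. The uniqueness in Lemma \ref{xi} holds analytically, with the same proof, so it suffices to check the two defining properties.

Invariance under the scalar matrix $c$ shows that $[c]_*$ replaces the cycle $\Phi$ by its push-forward, which is $\Phi$, and replaces $h$ by $c^{-2}h$. This does not change the integral over the ray. The residue can be computed for fixed $h$. Near a point $x$ of $Z$, the term indexed by $x$ integrates to a constant multiple of $\Phi(x)$ times the Bochner--Martinelli kernel, and the rest is smooth. This kernel represents the class of a point (see \cite[Ch.~5, \S1]{GH78}).
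\end{proof}

Now fix $z=x$, and let $\mathbf t=(t_1,\dots,t_d)$ be Hermitian matrices in $\mathfrak{gl}_n(F_\infty)$. The value of $\varphi(\cdot,x)$ on the tangent vectors $gt_j$ at $g$ is
\begin{equation}\label{gauss}
(-2)^dN(\det g)^{-1}\varphi_{\mathbf t}(g^{-1}x),\qquad\text{where }\varphi_{\mathbf t}(x)=e^{-|x|^2}\det(x^*t_1,\dots,x^*t_d)
\end{equation}
and $x^*$ is the conjugate transpose.

\subsection{Restriction to the formal group}

Since $\Sigma$ is $p$-ordinary, the formal group of $A$ is a formal torus whose torsion subgroup is $F_\Sigma^n/\cO_\Sigma^n$. It does not depend on $\Lambda$, and we take $L$ large enough to split it. Let $M=\cO_\Sigma^n$, written as row vectors. We identify $y\in M$ with the character $q^y$ of the formal torus that takes the value $\psi(yz)$ at a torsion point $z$. Put $\mathfrak A=\mathrm{Spec}\,W[[M]][1/p]$. The group $K$ acts on $\mathfrak A$, and there is a $\Gamma$-equivariant map $\mathfrak A\to A$. Non-zero points of $Z$ have non-zero reduction, so the preimage of $Z$ is the origin.

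A $\Z_p$-basis of $M$ gives coordinates $q_1,\dots,q_d$ on the torus and a volume form $dy$ on $M$. The pull-back of $\Omega^d$ has global sections
\[
\Omega=W[[M]][1/p]\cdot\frac{dq_1}{q_1}\wedge\dots\wedge\frac{dq_d}{q_d}.
\]
Viewing $W[[M]]$ as measures identifies $\Omega$ with the continuous dual of $C(M,L)\,dy$. This is equivariant, where $k\in K$ acts on forms on $M$ by pull-back along $y\mapsto yk$.

The pull-back of $\xi(\Phi)$ to $\mathfrak A\setminus0$ has residue $\Phi(0)[0]$. If $\Phi(0)=0$, it therefore extends uniquely to a class
\[
\widehat\xi(\Phi)\in\h^{d-1}(\Gamma,\Omega).
\]

\section{The $p$-adic $L$-function}

\subsection{Rankin--Selberg integrals}

We recall some facts from \cite{JS81} and \cite{JPSS83}. For $f\in\pi$, $f'\in\pi^\vee$ and a Schwartz function $\Psi$ on row vectors, put
\[
Z(s,\omega;f\otimes f'\otimes\Psi)=\int_{G(F)\backslash G(\A_F)}f(g)f'(g)\sum_{y\in F^n\setminus0}\Psi(yg)\,\omega(\det g)|\det g|^s\,dg,
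\]
where $KK^\Sigma$ has volume one. This continues meromorphically, and converges for all $s$ if $\Psi(0)=\int\Psi=0$. It is a product of local integrals $Z_v$ of Whittaker functions, and
\begin{equation}\label{complexres}
\Res_{s=1}Z(s,1;f\otimes f'\otimes\Psi)=\int\Psi\cdot\int_{G(F)\backslash G(\A_F)^1}ff'.
\end{equation}
The function $L^\Sigma(s,\pi\times\pi^\vee)$ has a simple pole at $s=1$. At $S$ and at infinity we use the Jacquet integrals as Whittaker functionals. By uniqueness, those on $I$ and $I'$ factor through $\pi_\Sigma$ and $\pi_\Sigma^\vee$.

Away from $S$ and infinity, there is a finite sum $x^\Sigma$ of tensors $w\otimes w'\otimes\widehat\Phi$ whose zeta integral is $L^\Sigma(s,\pi\times\pi^\vee\times\omega)$ for all $\omega$ unramified outside $S$. We take $K^\Sigma$ to fix all its constituents. Everything below is linear in this sum, so we write it as a single tensor.

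Let $y_0=(1,\dots,1)$. The point $(B,\overline B,y_0)$ has trivial stabiliser in $G$, and its orbit is open. The following is \cite[Proposition 1.4 and Theorem 1.6]{LLSS23}, after moving the base point used there to ours by an element of $\GL_n(\Z)$.

\begin{thm}[Li--Liu--Su--Sun]\label{llss}
Over a local field, let $u$ and $u'$ lie in the normalised inductions of $(\mu_i)$ from $B$ and of $(\mu_i')$ from $\overline B$. Suppose that the real part of the exponent of $\mu_j\mu_i'|\cdot|^s$ is less than $1$ for $i<j$, and positive for $i\geq j$. Then, for suitable Haar measures,
\[
\int_Gu(g)u'(g)\Psi(y_0g)|\det g|^s\,dg=\pm\prod_{i<j}\gamma(s,\mu_j\mu_i',\psi)\cdot Z_v(s,1;u\otimes u'\otimes\Psi),
\]
and the left side converges absolutely. The sign is a product of values of the characters at $-1$, with exponents depending only on $n$.
\end{thm}

Let $\tau_\omega\in I\otimes I'\otimes\mathcal S(F_\Sigma^n)$ be the function supported on the $K$-orbit of $(B,\overline B,y_0)$ such that
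\[
\tau_\omega(k,k,y_0k)=\omega_\Sigma(\det k)^{-1}\qquad(k\in K).
\]
Its integral over the open orbit is the volume of $K$, and remains so after any unramified twist of the inducing characters. Theorem \ref{llss} and meromorphic continuation give
\begin{equation}\label{localp}
\prod_{v\in S}Z_v(s,\omega;\tau_\omega)\doteq\epsilon_\theta\,\cE(s,\omega),
\end{equation}
both for $\omega=1$ and for $\omega$ of type $\Sigma$. Here $\epsilon_\theta$ is a sign depending only on $\theta$. We have used that $\omega_\Sigma(-1)=(-1)^r$ for every $\omega$ of type $\Sigma$.

At infinity, fix generators of $\h^b_\infty$ for $\pi$ and $\pi^\vee$. Take their exterior product with the cochain $\mathbf t\mapsto\widehat{\varphi_{\mathbf t}}$, contract $V$ with $V^\vee$, and evaluate on a basis of the Hermitian matrices. This is possible since $2b+d=rn^2$. Call the result $x_\infty$.

\begin{lem}\label{arch}
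We have $Z_\infty(1,N^{-1};x_\infty)\neq0$.
\end{lem}

\begin{proof}
The integral is a product over places, so we may take $r=1$. Twisting $\pi_\infty$ by a character does not affect the assertion. By purity, we may therefore assume that $V=V_\sigma\otimes\overline{V_\sigma^\vee}$.

Let $\cL$ be the line bundle on the flag variety $\mathrm{Fl}$ with global sections $V_\sigma^\vee$, and let $e$ be the tautological section of $\cL\otimes V_\sigma$. Then $\pi_\infty$ is the unitary principal series of smooth $(0,b)$-forms on $\mathrm{Fl}$ with values in $\cL\otimes\overline\cL^{-1}$. Invariant metrics identify this bundle with $\cL^2$, and $V$ with $V_\sigma\otimes V_\sigma$, equivariantly for $\mathrm U(n)$. Write $i_t$ for contraction with the holomorphic vector field of a Hermitian matrix $t$. Then
\[
t_1\wedge\dots\wedge t_b\longmapsto(i_{t_1}\cdots i_{t_b}\vol_{\mathrm{Fl}})\otimes e\otimes e
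\]
is a non-zero equivariant cochain, so it generates $\h^b_\infty$. The same applies to $\pi_\infty^\vee$, with a section $e'$.

Integration by parts in \eqref{gauss} shows that $\widehat{\varphi_{\mathbf t}}(y)$ is a constant multiple of $\det(yt_1,\dots,yt_n)$ times a Gaussian. Up to this constant, $\widehat{\varphi_{\mathbf t}}\,d\overline y$ is thus the contraction $i_{t_1}\cdots i_{t_n}$ of a Gaussian volume form on $\C^n$. It follows that $x_\infty$ is a non-zero multiple of
\[
m^2\cdot i_{t_1}\cdots i_{t_{n^2}}\vol,\qquad m=\langle e,e'\rangle,
\]
where $\vol$ is a positive volume form of finite mass on $\mathrm{Fl}\times\mathrm{Fl}\times\C^n$, and the $t_j$ are a complex basis of $\mathfrak{gl}_n(\C)$.

The open orbit is a copy of $\GL_n(\C)$. Its invariant holomorphic volume form takes a constant non-zero value on the vector fields $t_j$. The line bundle has the invariant trivialisation $m/\overline m$, under which $m^2$ becomes $|m|^2$. Finally, $N(\det g)^{-1}|\det g|=\overline{\det g}$ is the factor by which $g$ multiplies $d\overline y$. So the integral in Theorem \ref{llss} is a non-zero multiple of $\int|m|^2\vol>0$. All the exponents there have real part $1/2$, so the theorem applies and its $\gamma$-factors are finite.
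\end{proof}

\subsection{Construction and interpolation}

Let $\alpha$ and $\beta$ be the classes of degree $b$ attached to $w$ and $w'$, pulled back to $Y$. Fix an integer $a>1$ prime to $p$. Since $\int[a]\Phi=a^{2d}\int\Phi$, the function
\[
\Phi^\flat=([a]-1)([a]-a^{2d})\Phi
\]
has integral zero and vanishes at $0$. Let $\widehat\xi_i\in\h^{d-1}(Y_i,\Omega)$ be the class attached to $x\mapsto\Phi^\flat(g_i^{-1}x)$.

Put $M^\times=(\cO_\Sigma^\times)^n=y_0T_0$, and define a $T_0$-invariant form on $M$ by
\[
\nu=\mathbf 1_{M^\times}(y)\,\frac{dy}{N(y_1\cdots y_n)}.
\]
For a continuous function $\eta$ on $\cG$, define $\rho_{i,\eta}:\cT(1)\to C(M,\C_p)\,dy$ by integrating
\[
kT_0\longmapsto\eta\left(\frac{\det g_i\cdot\det k}{(yk)_1\cdots(yk)_n}\right)\cdot k\nu.
\]
This is well defined, and it is $\Gamma_i$-equivariant because global units are trivial in $\cG$. Put
\[
Z_p(\eta)=\sum_i\int_{Y_i}\rho_{i,\eta}(\alpha\cup\beta)\cup\widehat\xi_i.
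\]
Each integral is a finite sum of values of cochains, so $Z_p$ is a bounded measure on $\cG$. Let $\mathbf a\in\cG$ be the image of the idele $(a^\Sigma)^n$. Note that $\log_\Sigma\mathbf a=-d\log_pa$.

\begin{prop}\label{interp}
For $\omega$ of type $\Sigma$ we have
\[
Z_p(\widehat\omega)\doteq\epsilon_\theta\,(\widehat\omega(\mathbf a)-1)(\widehat\omega(\mathbf a)-a^{2d})\,\cE(1,\omega)\,L^\Sigma(1,\pi\times\pi^\vee\times\omega),
\]
with a constant independent of $\omega$.
\end{prop}

\begin{proof}
On $\cO_\Sigma^\times$ we have $\widehat\omega=\omega_\Sigma N^{-1}$. Hence the trilinear form on $\cD(\delta)\times\overline\cD(\delta^{-1})\times\Omega$ defined by $\rho_{i,\widehat\omega}$ is evaluation on a locally algebraic function. This function is the product of $\omega(\det g_i)\tau_\omega$ with the invariant element of $V_\Sigma^\vee\otimes V_\Sigma$. By Proposition \ref{hida}, we may replace $\alpha$ and $\beta$ by classical cuspidal classes.

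Write a locally constant function on $M$ as $\phi(y)=\sum_zc_z\psi(yz)$, with $z\in F_\Sigma^n/\cO_\Sigma^n$. Evaluating $\widehat\xi_i$ on $\phi$ gives the corresponding combination of the restrictions of the algebraic class to the torsion points $z$. Put $\Phi_\Sigma=\sum_zc_z\mathbf 1_{-z+\cO_\Sigma^n}$, so that $\widehat{\Phi_\Sigma}=\phi$. The invariant forms $dz$ and $\bigwedge dq_j/q_j$ are proportional. By Proposition \ref{analytic}, the evaluation is therefore represented, up to a constant, by
\[
\int_{\R_{>0}}\sum_{x\in F^n}\Phi^\flat(g_i^{-1}x)\Phi_\Sigma(x)\,\varphi(th,x).
\]
This form has moderate growth and cusp forms decay rapidly, so the cup product is the integral of the exterior product (see \cite[\S5]{Bor81}).

Combine the integrals over $Y$ and over $\R_{>0}$, and use \eqref{gauss}. We obtain a sum of integrals
\[
\int_{G(F)\backslash G(\A_F)}f(g)f'(g)\,\omega(\det g)\sum_{x\in F^n}\boldsymbol\Phi(g^{-1}x)\,dg,\qquad\boldsymbol\Phi=\varphi_{\mathbf t}\otimes\Phi_\Sigma\otimes\Phi^\flat.
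\]
By Poisson summation, the inner sum equals $|\det g|\sum_{y\neq0}\widehat{\boldsymbol\Phi}(yg)$. Thus
\[
Z_p(\widehat\omega)\doteq Z\big(1,\omega;x_\infty\otimes\tau_\omega\otimes(w\otimes w'\otimes\widehat{\Phi^\flat})\big).
\]
Translating $g$ by the central element $a^\Sigma$ shows that, at $s=1$, replacing $\Phi$ by $[a]\Phi$ multiplies the zeta integral by $\widehat\omega(\mathbf a)$. The result now follows from \eqref{localp}, Lemma \ref{arch} and the choice of $x^\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The complex absolute value of $\widehat\omega(\mathbf a)$ is $a^d$, so neither $\mathbf a-1$ nor $\mathbf a-a^{2d}$ vanishes at any $\widehat\omega$. With the constant of Proposition \ref{interp}, we define
\begin{equation}\label{def}
L_p(\pi\times\pi^\vee)\doteq\frac{\epsilon_\theta\,Z_p}{(\mathbf a-1)(\mathbf a-a^{2d})}.
\end{equation}
It is unique because the values at the $\widehat\omega$ determine a measure.
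\end{proof}

\section{The residue}

\subsection{The cycle class of the origin}

In this section all groups are discrete. The class $[0]\in\h^d_{\{0\}}(\mathfrak A,\Omega)$ is $K$-invariant, and local cohomology vanishes in lower degrees. So $[0]$ defines an equivariant class with support, and hence a class
\[
\kappa\in\h^d(K,\Omega).
\]
We show that $\kappa$ is Haar measure on $M$, placed in degree $d$. Let $\cA^j$ be the space of locally analytic $j$-forms on $M$, and let $C^\infty(M)$ be the space of locally constant functions. By the Poincar\'e lemma on small balls, the de Rham complex
\begin{equation}\label{derham}
0\to C^\infty(M)\to\cA^0\to\dots\to\cA^d\to0
\end{equation}
is exact. Push it out along the Haar integral $C^\infty(M)\to L$ of total mass one. This gives a class $\kappa'\in\mathrm{Ext}^d_K(\cA^d,L)=\h^d(K,(\cA^d)^*)$, where the star denotes the algebraic dual.

\begin{prop}\label{haar}
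The image of $\kappa$ under $\Omega\to(\cA^d)^*$ is $\pm\kappa'$.
\end{prop}

\begin{proof}
Let $M$ act on \eqref{derham} by translations. The dual action on $\Omega$ is multiplication by the units $q^y$. These equal $1$ at the origin, so they fix $[0]$. Thus both classes extend to $M\rtimes K$.

Let $M_0\cong\Z^d$ be the span of our basis of $M$. Its difference operators shift the Mahler coefficients of a locally analytic function. Each of them is therefore surjective, with kernel the functions of the remaining variables. So $\h_j(M_0,\cA^d)$ vanishes for $j<d$, and equals $L\,dy$ for $j=d$. Dualise, and apply the Hochschild--Serre sequence to $M_0\lhd M\lhd M\rtimes K$. This shows that a class in $\h^d(M\rtimes K,(\cA^d)^*)$ is determined by the element of $\h^d(M_0,L)$ obtained by restricting to $M_0$ and evaluating on $dy$.

The class $[0]$ is the Koszul class of the regular sequence $q_1-1,\dots,q_d-1$, multiplied by $\bigwedge dq_j/q_j$. This Koszul complex also computes the cohomology of $M_0$. So $\kappa$ gives the standard generator of $\h^d(\Z^d,\Z)$, up to sign. If $y^{(1)},\dots,y^{(d)}$ are the coordinates on $M$, then \eqref{derham} contains the tensor product of the complexes $L\oplus Ly^{(j)}\to L\,dy^{(j)}$. So $\kappa'$ gives $\pm y^{(1)}\cup\dots\cup y^{(d)}$, which is the same generator.
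\end{proof}

For $\eta=1$, all the maps $\rho_{i,\eta}$ equal the $K$-equivariant map $\rho:\cT(1)\to\cA^d$ given by $k\mapsto k\nu$. It takes values in $\cA^d$ because the forms $k\nu$ are analytic on balls of a fixed radius. Let $\ell_1,\dots,\ell_d$ be the homomorphisms $t\mapsto\log_p\sigma(t_i)$ of $T_0$.

\begin{cor}\label{yoneda}
In $\mathrm{Ext}^d_K(\cT(1),L)$ we have
\[
\rho^*\kappa'\doteq\vol(M^\times)\cdot\mathrm{mass}\circ D_{\ell_1}\circ\dots\circ D_{\ell_d},
\]
where $D_\ell$ is the class of the extension $\cT(P_\ell)$ and $\mathrm{mass}:\cT(1)\to L$ is the total mass.
\end{cor}

\begin{proof}
View each $\ell_j$ as a function on $M^\times\cong T_0$, and extend forms on $M^\times$ by zero. Then \eqref{derham} contains the $T_0$-stable subcomplex
\[
P^\bullet=\bigotimes_j\big(L\oplus L\ell_j\to L\,d\ell_j\big).
\]
It resolves $L\cdot\mathbf 1_{M^\times}$, and its top term is spanned by $d\ell_1\wedge\dots\wedge d\ell_d\doteq\nu$. Since $L\oplus L\ell_j\cong P_{\ell_j}$, its class is the Yoneda product of the $P_{\ell_j}$, up to sign.

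The action of $K$ gives a map of exact sequences from $\cT(P^\bullet)$ to \eqref{derham}. On the top terms, it is a constant multiple of $\rho$. On the kernels, it is $k\mapsto k\mathbf 1_{M^\times}$, whose composite with the Haar integral is $\vol(M^\times)\cdot\mathrm{mass}$.
\end{proof}

\subsection{Completing the calculation}

Put $\Gamma_i'=\Gamma_i\times a^{\Z}\subset K$. Then $Y_i'=\Gamma_i'\backslash\cH$ is the product of $Y_i$ and a circle. The central element $a$ acts trivially on $\cT(1)$, so $\alpha\cup\beta$ pulls back to $Y'=\bigsqcup Y_i'$.

\begin{lem}\label{wang}
We have $Z_p(1)=\pm(1-a^{2d})\,\Phi(0)\displaystyle\int_{Y'}\rho(\alpha\cup\beta)\cup\kappa$.
\end{lem}

\begin{proof}
Fix $i$. Let $\xi'$ be the Eisenstein class of the $g_i$-translate of $([a]-a^{2d})\Phi$, pulled back to $\mathfrak A\setminus0$. Its residue is $c[0]$, where $c=(1-a^{2d})\Phi(0)$. By \eqref{pullback}, $\widehat\xi_i$ is the unique extension of $([a]^*-1)\xi'$ to $\mathfrak A$.

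An injective resolution of $\Omega$ as a $\Gamma_i'$-equivariant sheaf gives an exact sequence of complexes
\[
0\to C_0\to C\to C^\circ\to0.
\]
They compute the $\Gamma_i$-equivariant cohomology with support at $0$, on $\mathfrak A$ and on $\mathfrak A\setminus0$, respectively. The mapping fibres of $[a]^*-1$ compute the same groups for $\Gamma_i'$.

Represent the $\Gamma_i'$-equivariant class $c[0]$ by $(x_0,x_1)\in C_0^d\oplus C_0^{d-1}$, so that $dx_1=([a]^*-1)x_0$. As $\xi'$ has residue $c[0]$, it is the image of a cochain $y\in C^{d-1}$ with $dy=x_0$. Then $y'=([a]^*-1)y-x_1$ is a cocycle that restricts to $([a]^*-1)\xi'$, so it represents $\widehat\xi_i$. On the other hand, subtracting the coboundary of $(y,0)$ from $(x_0,x_1)$ shows that $(0,-y')$ represents $c\kappa$. After pairing with a class whose coefficients are fixed by $a$, integrating $c\kappa$ over the circle therefore gives $\pm\widehat\xi_i$.
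\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By \eqref{def}, the pole at $s=1$ is at most simple, and its residue is a constant multiple of $\epsilon_\theta Z_p(1)/((1-a^{2d})\log_pa)$. Lemma \ref{wang}, Proposition \ref{haar} and Corollary \ref{yoneda} give
\[
\Res_{s=1}L_p(\pi\times\pi^\vee,s)\doteq\frac{\epsilon_\theta\,\Phi(0)\,\vol(M^\times)}{\log_pa}\int_{Y'}\mathrm{mass}\big(D_{\ell_1}\cdots D_{\ell_d}(\alpha\cup\beta)\big).
\]
The product of the $D_{\ell_j}$ is alternating and multilinear in the $\ell_j$. At the cost of a constant, we may replace the $\ell_j$ by the $l$ homomorphisms that define $D_1,\dots,D_l$, together with the $r$ homomorphisms $\log_p\sigma\circ\det$. By \eqref{natural}, the first $l$ operators take $\alpha\cup\beta$ to $\Reg_\Sigma(\pi)\cdot(*\alpha\cup\beta)$.

The last $r$ homomorphisms extend to $K$, so their operators are cup products with the classes $\log_p\sigma\circ\det\in\h^1(\Gamma_i',L)$. These classes are pulled back from $\cO_F^\times\times a^{\Z}$, which has rank $r$. In its top cohomology we have
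\[
\bigwedge_{\sigma\in\Sigma}\log_p\sigma=\frac{R_p}{R_\infty}\cdot\frac{\log_pa}{\log a}\cdot\bigwedge_{\sigma\in\Sigma}\log|\sigma|.
\]
Indeed, evaluate both sides on $\varepsilon_1\wedge\dots\wedge\varepsilon_{r-1}\wedge a$, and use that $N(\varepsilon_j)$ is a root of unity.

The class $\log|\sigma\circ\det|$ is represented on $Y'$ by the form $d\log|\sigma(\det g)|$. By Proposition \ref{hida}, $\mathrm{mass}(*\alpha\cup\beta)$ is represented by the volume form of $X$ multiplied by a function $\mathcal F$, which is a sum of products $ff'$ of cusp forms. The component of $\mathcal F$ at $S$ is the element $\tau\in I\otimes I'$ supported on the $K$-orbit of $(B,\overline B)$ with $\tau(k,k)=1$. The function $\mathcal F$ is invariant under the centre, and the length of the circle is proportional to $\log a$. So both logarithms of $a$ cancel, and
\begin{equation}\label{padicres}
\Res_{s=1}L_p(\pi\times\pi^\vee,s)\doteq\epsilon_\theta\,\frac{R_p}{R_\infty}\,\Reg_\Sigma(\pi)\cdot\Phi(0)\,\vol(M^\times)\int_{G(F)\backslash G(\A_F)^1}\mathcal F.
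\end{equation}

Let $x_\infty'$ be the tensor product of the archimedean component of $\mathcal F$ with a Gaussian of integral one. We have $\int\widehat\Phi=\Phi(0)$ and $\int\tau_1\,dy=\vol(M^\times)\,\tau$. Hence \eqref{complexres} and \eqref{localp} give
\begin{align*}
\Phi(0)\,\vol(M^\times)\int\mathcal F&=\Res_{s=1}Z(s,1;x_\infty'\otimes\tau_1\otimes x^\Sigma)\\
&\doteq\epsilon_\theta\,Z_\infty(1,1;x_\infty')\,\cE(1,1)\Res_{s=1}L^\Sigma(s,\pi\times\pi^\vee).
\end{align*}
The archimedean integral converges at $s=1$ and depends only on $V$. By \eqref{complexres}, it is a non-zero multiple of the invariant pairing on $\pi_\infty\otimes\pi_\infty^\vee$, applied to the archimedean component of $\mathcal F$. This is the Poincar\'e pairing of generators in degrees $b+l$ and $b$, so it is non-zero. Substituting in \eqref{padicres} completes the proof.
\end{proof}

\section{Eigenvarieties}

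\subsection{The non-abelian Leopoldt conjecture}

Suppose now that $\pi$ is ordinary at every prime above $p$. The completed local ring of weight space at $\pi$ is $\mathbf\Lambda=L[[w_1,\dots,w_l,w_1',\dots,w_l']]$. Here the $w_j$ are the coordinates dual to the homomorphisms defining the $D_j$, and the $w_j'$ are their analogues for $\Sb$. Put $\mathbf\Lambda'=L[[w']]$.

Localising Hida's complex at $\pi$ gives a minimal complex $C$ of finite free $\mathbf\Lambda$-modules (see \cite[\S6]{KT17}). Its reduction modulo the maximal ideal is $\h^*_\infty\otimes Q$, where $Q$ is the space of vectors of the chosen level in the part of $\pi$ away from $p$ and infinity. The completed local ring $\mathbb T$ of the eigenvariety is the $\mathbf\Lambda$-algebra generated by the good Hecke operators and the $U_t$, acting on $\h^*(C)$. Hida's conjecture at $\pi$ says that $\dim\mathbb T=l$. The eigenvariety is \'etale over the weights in $\Sb$ if $\mathbf\Lambda'\to\mathbb T$ is an isomorphism.

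Theorem \ref{C} follows from Theorem \ref{B} and the next proposition, which is a variant of an argument in \cite{HT17}.

\begin{prop}\label{etale}
The following are equivalent:
\begin{itemize}
\item[(i)] $\Reg_\Sigma(\pi)\neq0$;
\item[(ii)] $\h^*_\infty$ is free of rank one over the exterior algebra on $D_1,\dots,D_l$;
\item[(iii)] $\mathbf\Lambda'\to\mathbb T$ is an isomorphism.
\end{itemize}
\end{prop}

\begin{proof}
By the definition of the connecting maps, the linear part of the differential of $C/(w')$ is $\sum w_jD_j$. In particular the $D_j$ generate an action of an exterior algebra. Every non-zero ideal of this algebra contains $D_1\cdots D_l$, and $\dim\h^*_\infty=2^l$. So (i) and (ii) are equivalent.

Assume (ii). The associated graded complex of $C/(w')$ is then a Koszul complex tensored with $Q$. Hence $C/(w')$ has cohomology $Q$ in degree $b+l$, and none elsewhere. Lift a basis to get a map $\mathbf\Lambda'\otimes Q[-b-l]\to C$. It is a quasi-isomorphism modulo $w'$, and so is a quasi-isomorphism by completeness. The full tame Hecke algebra acts absolutely irreducibly on $Q$. By Nakayama's lemma it spans $\mathrm{End}_{\mathbf\Lambda'}\h^{b+l}(C)$. Since $\mathbb T$ commutes with it, $\mathbb T=\mathbf\Lambda'$.

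Assume (iii). The complex $C$ has length $l$, and its cohomology has support of codimension at least $l$. By \cite[Lemma 6.2]{CG18}, it resolves $H=\h^{b+l}(C)$, and $H$ has depth $l$. Thus $H$ is free over the regular ring $\mathbb T=\mathbf\Lambda'$. Hence $C/(w')$ is a minimal free resolution over $L[[w]]$ of $H/(w')$, which is killed by the $w_j$. It is therefore a sum of Koszul complexes, and (i) follows.
\end{proof}

\subsection{Bianchi modular forms}

Let $F$ be imaginary quadratic with $p=\mathfrak p\overline{\mathfrak p}$ split, and take $S=\{\mathfrak p\}$. Then $R_p=R_\infty=1$. By Theorem \ref{B}, the function $\zeta_{\mathfrak p}(s)$ attached to the trivial representation of $\GL_1$ has a simple pole at $s=1$.

Let $f$ be a cuspidal Bianchi newform of weight $(k,k)$, ordinary at both primes above $p$, and let $\pi$ be its automorphic representation. Write $f^c$ for its conjugate under $\mathrm{Gal}(F/\Q)$. Define
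\[
L_{\mathfrak p}(\Ad f,s)=\frac{L_p(\pi\times\pi^\vee,s)}{\zeta_{\mathfrak p}(s)},\qquad L^*_{\mathfrak p}(f)=\frac{L_{\mathfrak p}(\Ad f,1)}{\cE(1,1)\,L^\Sigma(1,\Ad f)}.
\]

\begin{cor}\label{bianchi}
If $L^*_{\mathfrak p}(f)$ and $L^*_{\mathfrak p}(f^c)$ are not both zero, then the eigenvariety is a smooth curve at $f$. Its tangent line maps isomorphically onto the line
\[
L^*_{\mathfrak p}(f)\,dk_{\mathfrak p}=L^*_{\mathfrak p}(f^c)\,dk_{\overline{\mathfrak p}}
\]
in weight space. In particular, if $f$ lies in a family of parallel weight, then $L^*_{\mathfrak p}(f)=L^*_{\mathfrak p}(f^c)$.
\end{cor}

\begin{proof}
By Theorem \ref{B}, we have $L^*_{\mathfrak p}(f)\doteq\Reg_\Sigma(\pi)$ and $L^*_{\mathfrak p}(f^c)\doteq\Reg_\Sigma(\pi^c)$, with the same constant. Conjugation interchanges $\Sigma$ and $\Sb$, and reverses the orientation of hyperbolic $3$-space. So $\Reg_{\Sb}(\pi)=-\Reg_\Sigma(\pi^c)$. Smoothness follows from Proposition \ref{etale}, applied to $\Sigma$ or to $\Sb$. The complex $C$ has two terms, and the linear part of its differential is $(\Reg_\Sigma(\pi)w+\Reg_{\Sb}(\pi)w')\cdot*$. This gives the tangent line.
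\end{proof}

\section{Further remarks}

\subsection{Non-vanishing}

When $F$ is a CM field, the condition $R_p\neq0$ is Leopoldt's conjecture for its totally real subfield. In general it follows from the algebraic independence of $p$-adic logarithms, a proof of which has recently been announced by OpenAI (see \cite[\S9]{Fen26}). We have not used this.

The non-vanishing of $\Reg_\Sigma(\pi)$ remains open. By \cite{HT17} and \cite{PV21}, one expects this number to be the ratio of a $p$-adic regulator and a Beilinson regulator on the motivic cohomology of $\Ad\,\pi(1)$. Theorem \ref{B} is then an automorphic form of the $p$-adic Beilinson conjecture for the adjoint motive. For recent work on the adjoint Selmer group over CM fields, see \cite{AHTW26}.

\subsection{Exceptional zeros}

We have only used characters that are unramified at $\overline S$. Allowing ramification there should give a $p$-adic $L$-function in more variables, whose Euler factors at $\overline S$ vanish at the trivial character. We expect its leading term to be the residue computed here, multiplied by an $\cL$-invariant formed from the derivatives of the $U_t$-eigenvalues along the eigenvariety. This would be an adjoint analogue of the main theorem of \cite{BW19}.

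\end{document}
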